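\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fv}{\mathfrak v}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\Ad}{\mathop{\rm Ad}\nolimits}
\let\Ga=\Gamma \let\ga=\gamma \let\ep=\varepsilon \let\si=\sigma

\title{\bf On affine crystallographic groups\\ with a simple Levi factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove Auslander's conjecture for groups whose Zariski closure is
simple modulo its unipotent radical, provided that the Weyl group of the
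simple quotient contains $-1$: no such group is crystallographic. The
dimension, the real rank and the unipotent radical are arbitrary. The
result covers $\SO(k+1,k)$ and $G_2$, for which proper actions exist and
cohomological dimension gives no obstruction.
\end{abstract}

\section{Introduction}

Let $\Ga$ be a group of affine transformations acting properly on $\R^n$.
If $\Ga$ is torsion free, then $\R^n/\Ga$ is a complete affine manifold.
It is flat pseudo-Riemannian when the linear parts preserve a nondegenerate
quadratic form. The group is called \emph{crystallographic} if the quotient
is compact. Auslander's conjecture asserts that every crystallographic group
is virtually solvable. This question stands behind the work of Gichev and
Morozov \cite{GM} on causal flat Lorentzian manifolds; see \cite{DDGS} for a
survey.

The conjecture was proved by Fried and Goldman \cite{FG} for $n=3$ and by
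Goldman and Kamishima \cite{GK} in Lorentzian signature. Grunewald and
Margulis \cite{GrM} and Tomanov \cite{To} treated Levi factors of rank one.
Abels, Margulis and Soifer proved it in signature $(n-2,2)$ \cite{AMS05} and
for $n\le6$ \cite{AMS20}. Tomanov \cite{To} extended the conjecture to
spaces $G/H$, where $H$ contains a maximal reductive subgroup of $G$; the
case of nilpotent groups is studied in \cite{BDD}.

These proofs either compare $n$ with the dimension of a symmetric space, or
show that the action is not proper by means of Margulis' invariant
\cite{Ma}. Both methods fail for $\SO(k+1,k)$, $k\ge3$ odd, and for $G_2$:
the symmetric space is large, and proper actions exist \cite{AMS02,Sm}. If
the linear part is reducible, there is a further difficulty. The
displacement in one composition factor then depends on the position in the
others, so the factors cannot be treated separately.

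We prove the conjecture, also in Tomanov's form, when the Zariski closure is
simple modulo its unipotent radical and the Weyl group contains $-1$. The
main cases are the two series just mentioned. If the standard module occurs
at least twice, compactness forces the linear part to grow so fast that its
limit flags become tangent, and this destroys properness. If it occurs once,
we show that the action is already proper on a certain affine bundle. We
then count translates of a fundamental domain and find more of them than
volume allows.

This is not the whole conjecture. We do not treat several simple factors,
central tori, or restricted root systems of types $A_r$ $(r\ge2)$,
$D_{2r+1}$ and $E_6$.

Several tools come from elsewhere. The use of generic products follows
\cite{AMS95,Be,Qu}, and the role of the longest Weyl element was found in
\cite{AMS02,Sm}. Lemma~\ref{even} is an opposite sign lemma in the sense of
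\cite{Ma}, in the spirit of the theory of nilpotent semigroups \cite{AV}.
Lemma~\ref{zass} adapts the argument of Zassenhaus and Auslander.
Lemma~\ref{fibre} is a topological analogue of the high entropy method
\cite{EK}, and Lemma~\ref{turn} uses Furstenberg's idea of taking limits of
subtrees. Moving a fundamental domain along a subspace, as in
Lemma~\ref{proper}, is suggested by \cite{KT}.

\section{Preliminaries and statement of results}

We identify algebraic groups with their groups of real points and regard
complex groups as real ones. The Weyl group of a real group is its
restricted Weyl group.

\begin{theorem}\label{affine}
Let $\Ga$ be an affine crystallographic group, and let $L$ be the identity
component of the Zariski closure of its linear part. Then the quotient of
$L$ by its unipotent radical is not a simple group whose Weyl group
contains $-1$.
\end{theorem}

The hypothesis on the Weyl group holds, for instance, for $\SO(p,q)$ with
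$p\ne q$, for $\mathrm{SU}(p,q)$, for all symplectic groups, and for all
forms of $G_2,F_4,E_7,E_8$.

Throughout, $G=S\ltimes U$, where $U$ is unipotent and $S$ is Zariski
connected and noncompact with simple Lie algebra. \emph{We assume that the
Weyl group of $S$ contains $-1$.} Let $\ell:G\to S$ be the projection,
$H\supseteq S$ an algebraic subgroup, $Y=G/H$, and $o$ the base point.

\begin{theorem}\label{main}
No Zariski dense subgroup of $G$ acts properly and cocompactly on $Y$.
\end{theorem}

Take a central series of $U$ by normal subgroups of $G$ with irreducible
quotients, and choose $S$-invariant complements. This gives coordinates
$y=(y_1,\dots,y_r)$ on $Y$ in which $S$ acts linearly and
\begin{equation}\label{tower}
(gy)_i=\ell(g)y_i+\Phi_i(g;y_1,\dots,y_{i-1}),
\end{equation}
with polynomial $\Phi_i$. The irreducible $S$-modules in which the $y_i$
vary are called the \emph{layers}.

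Let $K$ be a maximal compact subgroup of $S$ and $P=MAN$ a minimal parabolic
subgroup, $M\subset K$. Let $\mu:S\to\fa^+$ be the Cartan projection; we
write $\mu(g)$ for $\mu(\ell(g))$. For $z\in MA$, $\log z$ is the logarithm
of its $A$-component. Fix a maximal torus $T_M$ of $M$ and an element
$w\in K$ that normalizes $T_MA$ and sends all positive roots to negative
ones. Then $w$ acts on $\fa$ as $-1$. A layer is \emph{even} if $w$ fixes
every vector in it that is fixed by $A$ and by the normalizer of $T_M$ in
$M^\circ$.

We call $S$ \emph{exceptional} if it is $\SO(k+1,k)$ or $\SO(2k+1,\C)$ with
$k\ge3$ odd, or the split or complex $G_2$ (then $k=3$). Its standard
module is $V=\K^{2k+1}$, where $\K=\R$ or $\C$; put $\kappa=\dim_\R\K$. Let
$e_0,e_{\pm1},\dots,e_{\pm k}$ be a basis of weight vectors with weights
$0,\pm\mu_i$, where $\mu_1\ge\dots\ge\mu_k\ge0$ on $\fa^+$. Then
$we_0=-e_0$. Set
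\[
V_{\pm j}=\langle e_{\pm1},\dots,e_{\pm j}\rangle,\qquad
\chi=\kappa(\mu_1+\dots+\mu_k),\qquad \mu_{k+1}=0 .
\]

\begin{theorem}\label{parts}
Let a Zariski dense subgroup $\Ga\subset G$ act properly on $Y$.
\begin{itemize}
\item[1)] Some layer is not even.
\end{itemize}
Suppose further that $S$ is exceptional, that each layer is $V$ or trivial,
and that $\ell$ embeds $\Ga$ in $S$ as a discrete subgroup.
\begin{itemize}
\item[2)] If $S=\SO(V)$, then $\sum_{\ga\in\Ga}e^{-2\chi(\mu(\ga))}<\infty$.
\item[3)] If $V$ occurs exactly once, then $Y/\Ga$ is not compact.
\end{itemize}
\end{theorem}

\begin{example}\rm
Let $G$ consist of the maps
\[
(y_1,y_2)\mapsto(gy_1+v_1,\ gy_2+Zgy_1+v_2),\qquad
g\in\SO(k+1,k),\ Z\in\mathfrak{so}(V),
\]
of $V\oplus V$. They are isometries of the flat metric
$\langle dy_1,dy_2\rangle$, and their linear parts form a non-reductive
group. For $k\ge5$ the symmetric space of $S$ has dimension greater than
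$\dim Y$. By Theorem~\ref{main}, no compact complete flat manifold has
holonomy Zariski dense in $G$.
\end{example}

We use the following results of Benoist \cite{Be}. A Zariski dense subgroup
of $S$ contains loxodromic elements, and their Jordan projections generate a
cone with nonempty interior. Its limit set $\Lambda\subset S/P$ is the
unique minimal closed invariant set. The pairs of attracting and repelling
flags of loxodromic elements are dense in $\Lambda\times\Lambda$, and
nonempty open subsets of $\Lambda$ are Zariski dense. We put $\xi^+=P\in
S/P$ and $\xi^-=w\xi^+$.

Let $S$ be exceptional. A sequence $g_n\in S$ has \emph{rank} $j$ if
$\mu_j(g_n)\to\infty$ and $\mu_{j+1}(g_n)$ is bounded. By the Cartan
decomposition, a subsequence of the graphs of $g_n$ then converges to
\[
(I,c,I')=\{(v',v)\in I'^\bot\times I^\bot:\ c[v']=[v]\},
\]
where $I,I'$ are isotropic $j$-planes and
$c:I'^\bot/I'\to I^\bot/I$ is an isometry. We call this a \emph{limit}. It
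is a \emph{turn} if $I=I'$, and a \emph{trivial turn} if also $c=1$ and
$j\ge1$. The set of limits of a given group is closed.

Two $j$-planes $I,J$ are \emph{transverse} if $I\cap J^\bot=0$. Then
$I^\bot/I$ and $J^\bot/J$ are both identified with $I^\bot\cap J^\bot$. The
resulting isometry is the \emph{transport}. If $g_n\to(I,c,I')$,
$g'_n\to(J,d,J')$, and $I',J$ are transverse, then
$g_ng_n'\to(I,c\circ{\rm transport}\circ d,J')$.

The same holds for affine maps that send some bounded sequence to a bounded
sequence. The spaces $I^\bot$ are then replaced by parallel affine subspaces
$E$, called \emph{leaves}, and $c$ and the transports are affine isometries
of the quotients $E/I$.

\section{Proof of results}

The letters $c,C$ also denote positive constants, which may change from line
to line.

Let $b\in\fa^+$. Write $\fg=\fg^-\oplus\fg^0\oplus\fg^+$ according to the
signs of the eigenvalues of ${\rm ad}\,b$. Let $G^\pm=\exp\fg^\pm$ and let
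$G^0$ be the centralizer of $b$. The set $\cO=G^-G^0G^+$ is Zariski open and
is the preimage of $\ell(\cO)$. For $g\in\cO$ write $g=n^-(g)z(g)n^+(g)$. If
$g,g'$ and $h'=n^+(g)hn^-(g')$ lie in $\cO$, then so does $ghg'$, and
\begin{equation}\label{prod}
\begin{gathered}
z(ghg')=z(g)z(h')z(g'),\\
n^-(ghg')=n^-(g)\,z(g)n^-(h')z(g)^{-1},\\
n^+(ghg')=z(g')^{-1}n^+(h')z(g')\,n^+(g').
\end{gathered}
\end{equation}
Fix a $K$-invariant norm. Let $\Sigma_\ep$ be the set of $g\in\cO$ such that
\[
\|\log n^-(g)\|+\|\Ad z(g)|_{\fg^-}\|\le\ep,\qquad
\|\log n^+(g)\|+\|\Ad z(g)^{-1}|_{\fg^+}\|\le\ep .
\]
By (\ref{prod}), for small $\ep$ this is a semigroup. It is invariant under
$g\mapsto g^*=wg^{-1}w^{-1}$. For $g,g'\in\Sigma_\ep$ we have
$z(gg')=z(g)\,z'\,z(g')$, where $z'$ is bounded, and $z'=1+O(\eta)$ if one
of $g,g'$ lies in $\Sigma_\eta$.

An element is \emph{hyperbolic} (for $b$) if it is conjugate to an element
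of $G^0$ that has a power in $\Sigma_\ep$. This depends only on its image in
$S$, since the $\fg^\pm$-components in $U$ can be removed successively by
conjugation. By the contraction principle, $zh$ is hyperbolic if $h$ lies in
a given compact subset of $\cO\cap S$ and $z\in G^0\cap S\cap\Sigma_\eta$
with $\eta$ small.

For the group $S$ itself and regular $b$, we fix a small $\ep$ and write
$\Sigma$ for $\Sigma_\ep$. An element $\nu\in N^-=wNw^{-1}$ is \emph{short}
if $\|\log\nu\|\le\ep$. A set $\cF\subset\Sigma$ is \emph{separated} if
$n^-(t\nu)\ne n^-(t'\nu')$ for all distinct $t,t'\in\cF$ and all short
$\nu,\nu'$. Multiplication is then injective on $\cF\times\Sigma$. After
conjugation, any Zariski dense subgroup of $S$ contains an element
$g_0\in\Sigma\cap MA$.

\begin{lemma}\label{semi}
Let $\Ga\subset S$ be Zariski dense and contain $g_0\in\Sigma\cap MA$.
\begin{itemize}
\item[1)] On $\Sigma$ we have $\mu(g)=\log z(g)+O(1)$ and
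$\mu(gg')=\mu(g)+\mu(g')+O(1)$.
\item[2)] If $t,t'\in\Sigma$, $|\mu(t)-\mu(t')|\le C$ and
$n^-(t\nu)=n^-(t'\nu')$ for some short $\nu,\nu'$, then $t^{-1}t'$ is
bounded in terms of $C$.
\item[3)] There is a finite set $F\subset\Ga$ such that $FgF$ meets $\Sigma$
for every $g\in S$.
\end{itemize}
\end{lemma}
\begin{proof}
By (\ref{prod}), $t\nu=n^-(t\nu)\,z\,n$, where $n$ and $z(t)^{-1}z$ are
bounded. This and (\ref{prod}) give 1) and 2).

For 3), consider any sequence $g_n=q_na_nq'_n$ in Cartan decomposition. Pass
to a subsequence along which $q_n$, $q_n'$ and $\Ad a_n|_{N^-}$ converge. By
(\ref{prod}), for $(f,f')$ in a nonempty Zariski open set, the elements
$n^\pm(fg_nf')$ and $a_n^{-1}z(fg_nf')$ are bounded for large $n$. Choose
such $f,f'\in\Ga$. Then $g_0^lfg_nf'g_0^l\in\Sigma$ for a fixed $l$ and all
large $n$. As $\Ga$ is countable, 3) follows by contradiction.
\end{proof}

A linear form $\lambda$ on $\fa$ is \emph{small} for a discrete group
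$\Ga\subset S$ if the series
$\sum_\Ga e^{-\lambda(\mu(\ga))-\delta|\mu(\ga)|}$ converges for every
$\delta>0$.

\begin{lemma}\label{heavy}
Let $\Ga\subset S$ be discrete. Let $\Ga'$ be a Zariski dense normal
subgroup that contains $g_0$ and has nilpotent quotient. If $\lambda$ is not
small for $\Ga$, then for every $C$ there are $b\in\fa$ and a finite
separated set $\cF\subset\Ga'\cap\Sigma$ with $|\mu(t)-b|\le1$ on $\cF$ and
$|\cF|\ge Ce^{\lambda(b)}$.
\end{lemma}
\begin{proof}
For some $\delta>0$ there are arbitrarily distant $b$ such that at least
$e^{\lambda(b)+\delta|b|}$ elements have $\mu$ within $1$ of $b$. By
Lemma~\ref{semi} and discreteness, we can move them into $\Sigma$ and
separate them, losing a bounded factor. This gives $\cF\subset\Ga$.

It remains to see that $\lambda$ is not small for $\Ga'$. The $|\cF|^n$
products of $n$ elements of $\cF$ have polynomially many images in
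$\Ga/\Ga'$. Take a most popular image. Choose $f_1\in\Ga'$ with $f_1w^{-1}$
in the big cell, and put $f=g_0^lf_1g_0^{-l}$ with $l$ so large that
$fw^{-1}\in\Sigma$. For products $a,a'$ with the chosen image, the elements
\[
afa'^{-1}=a\,(fw^{-1})\,a'^*\,w
\]
belong to $\Ga'$ and are distinct. They have $\mu=2nb+O(n)$, with a constant
independent of $\cF$. For large $C$ the claim follows.
\end{proof}

Suppose that $S$ is exceptional, that the first layer is $V$, and that
$\mu_k(b)>0$. Then $G^0$ acts on the line $\K e_0\subset V$ by translations.
If $\ga$ is hyperbolic and conjugate to $z\in G^0$, the translation
$\alpha(\ga)\in\K$ defined by $z$ is its \emph{Margulis invariant}.

\begin{lemma}\label{even}
A Zariski dense subgroup $\Ga\subset G$ does not act properly on $Y$ in
either of the following cases:
\begin{itemize}
\item[a)] all layers are even;
\item[b)] $S$ is exceptional, the first layer is $V$, the others are
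trivial, and for some $b$ with $\mu_k(b)>0$ the Margulis invariants of the
hyperbolic elements of $\Ga$ positively span $\K$.
\end{itemize}
\end{lemma}
\begin{proof}
In case a), let $b$ be the Jordan projection of a loxodromic element, chosen
so that no nonzero weight of $\fg$ vanishes on it. In both cases we may
assume, after conjugation, that $\Ga_\ep=\Ga\cap\Sigma_\ep$ contains an
element $g_0\in G^0$.

Let $Y^0$ be the fixed set of $\exp\R b$. The group $G^0$ acts on $Y^0$ as
$\bar M\ltimes\cN$, where $\cN$ is the image of $U\cap G^0$ and $\bar M$ is
compact and connected. Indeed, $\bar M$ is trivial in case b). In case a) it
is the image of $M$, whose components are represented in the split algebraic
torus \cite[\S14]{BT}, and that torus acts trivially.

Let $\fv$ be a complement to the derived algebra of $\cN$, invariant under
$\bar M$ and $w$. For $g\in\cO$ let $m(g)=u(g)r(g)$ be the image of $z(g)$,
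with $u(g)\in\cN$ and $r(g)\in\bar M$. Let $t(g)\in\fv$ be the class of
$u(g)$. Since $g$ sends $n^+(g)^{-1}o$ to $n^-(g)m(g)o$, it suffices to find
infinitely many $g\in\Ga_\ep$ with $m(g)o$ bounded.

\emph{Step 1.} Suppose that $t$ is bounded on $\Ga_\ep$ modulo an
$\bar M$-invariant subspace $\fv'$. Consider the image of $\Ga\cap\cO$ in
the Euclidean group $\bar M\ltimes\fv/\fv'$. The powers of $g_0$ are bounded
in this group, hence return to $1$. For $h,h'\in\Ga\cap\cO$, apply
(\ref{prod}) to $g_0^nhg_0^n\in\Ga_\ep$ and to $hg_0^nh'$. We see that the
closure of the image is a compact semigroup. It is therefore an algebraic
subgroup, and by Zariski density it is the whole group. In particular,
$\fv'=\fv$.

The case $\fv'=\fv$ of this argument shows that for each $\eta>0$ there is a
finite subset of $\Ga\cap\Sigma_\eta$ on which the values of $r$ are
$\eta$-dense in $\bar M$. We call its elements \emph{correctors}.

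\emph{Step 2.} Let $\cX\subset\fv$ be the closed cone of all limits of
$t(g_n)/s_n$, where $g_n\in\Ga_\ep$ and $s_n\to\infty$. Left multiplication
by correctors shows that $\cX$ is $\bar M$-invariant. As in
Lemma~\ref{heavy}, there are $f,f'\in\Ga$ with $fw^{-1},wf'\in\Sigma_\ep$.
For $g\in\Ga_\ep$ we have $fg^{-1}f'=(fw^{-1})g^*(wf')\in\Ga_\ep$. Hence
$\cX$ is invariant under $X\mapsto-wX$.

Given $g\in\Ga_\ep$, form the word $gc_1gc_2\cdots gc_n$. Choose the
correctors $c_i$ so that $r(g c_1\cdots gc_i)=1+O(\eta)$ for each $i$. Then
each piece $gc_i$ contributes
\begin{equation}\label{piece}
t(g)+O(\eta|t(g)|)+O_\eta(1)
\end{equation}
to $t$, and the same estimate holds in any quotient module of $\fv$. Hence
$t$ is bounded on $\Ga_\ep$ modulo the span of $\cX$. By Step 1, $\cX$ spans
$\fv$.

In case b), the image of $\cX$ in $\K$ contains every Margulis invariant
$\alpha(\ga)$. To see this, use the elements $g_0^lf\ga^nf'g_0^l$ with
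generic $f,f'\in\Ga$, fixed large $l$, and $n\to\infty$.

\emph{Step 3.} Let $\pi:\tilde\cN\to\cN$ be the projection from the free
nilpotent group on $\fv$ of the same class, and let $\delta_\rho$ be its
dilations. Let $\mathcal S\subset\tilde\cN$ be the semigroup generated by
$\exp\cX$. It has interior points because $\cX$ generates the Lie algebra
\cite{SJ}. It is invariant under $\bar M$ and under
$x\mapsto x^*=w(x)^{-1}$.

Let $x=\exp X_1\cdots\exp X_p\in\mathcal S$ and $\eta>0$. We claim that for
all large $\rho$ there is $g\in\Ga_\ep$ such that
\begin{equation}\label{approx}
u(g)=\pi(\delta_\rho x'),\quad x'=x(1+O(\eta)),\qquad
r(g),\ n^+(g)=1+O(\eta).
\end{equation}
Choose $g_i\in\Ga_\ep$ with $t(g_i)=s_i(X_i+O(\eta))$ and $s_i$ large. Write
$\lfloor\rho/s_1\rfloor$ copies of $g_1$, then $\lfloor\rho/s_2\rfloor$
copies of $g_2$, and so on, inserting correctors as in Step 2. Then $u(g)$
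is a product of $O(\rho)$ bounded factors with classes (\ref{piece}). Lift
them to $\tilde\cN$ and apply $\delta_{1/\rho}$. Up to $o(1)$, the product
is the endpoint of a horizontal path whose velocity is successively within
$O(\eta)$ of $X_1,\dots,X_p$. This proves (\ref{approx}).

\emph{Step 4.} We find an interior point $x$ of $\mathcal S$ such that
$\pi(\delta_\rho x)o=o$ for all $\rho$. Start with any interior point. In
case b), multiply it by elements of $\exp\cX$ so as to cancel its
translation in the first layer.

Suppose that the first $i-1$ coordinates of $\pi(\delta_\rho x)o$ vanish for
all $\rho$. By (\ref{tower}), the $i$-th coordinate is additive on such
elements $x$. Replace $x$ by the product of its images under a sufficiently
dense finite subgroup of $T_M$. Then do the same with representatives of the
Weyl group of $M^\circ$. The $i$-th coordinate is now fixed by $w$, since
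the layer is even. So it vanishes for $xx^*$, and we continue by induction.

\emph{Step 5.} Let $B$ be a compact neighbourhood of $1$ with
$xB^{-1}\subset\mathcal S$. For $y\in B$, apply (\ref{approx}) to $xy^{-1}$
with small $\eta$. If $g'\in\Ga_\ep$ and $m(g')o=\pi(\delta_\rho y')o$ with
$y'$ near $y$, then $m(gg')o\in\pi(\delta_\rho B)o$. By compactness, one
large $\rho$ serves for all $y\in B$. Starting from $g_0$, we can therefore
multiply on the left indefinitely while keeping $m(\cdot)o$ in
$\pi(\delta_\rho B)o$. The products contract $\fg^-$ more and more strongly,
so infinitely many of them are distinct.
\end{proof}

\begin{lemma}\label{zass}
Let $S=\SO(V)$, and let each layer be $V$ or trivial, with at least one
equal to $V$. If $\Ga$ is Zariski dense and $\ell(\Ga)$ has a trivial turn,
then $\Ga$ does not act properly on $Y$.
\end{lemma}
\begin{proof}
Let $\ell(X_n)=q_na_nq_n'$ converge to $(I,1,I)$, where $X_n\in\Ga$ and
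$q_n\to q$, $q_n'\to q'$ in $K$. We may assume that each weight of $\fg$ is
bounded on $\mu(X_n)$ or tends to $\pm\infty$. Choose $b\in\fa^+$ at which
the weights have the corresponding signs $0,\pm$. Let $B\subset V$ be the
kernel of $b$ and $Y^0$ the fixed set of $\exp\R b$. The group generated by
$G^0$ and $w$ acts on $Y^0$ through ${\rm O}(B)\ltimes\cN$, with $\cN$
unipotent. Let $m(g)$ be the image of $z(g)$. For $\ga\in\Ga$ put
\[
\tilde\ga=q^{-1}\ga qw^{-1},\qquad \hat\ga=wq^{-1}\ga q .
\]

Choose $f\in\Ga$ so that $q'f^{-1}q$, $\hat f$ and
$q'f^{\pm1}q'^{-1}w^{-1}$ lie in $\cO$. Put $h=fX_lf^{-1}$ and
$Z=X_nfX_n^{-1}$. By (\ref{prod}), $\hat h\in\cO$ for large $l$. The linear
part of $w^{-1}m(\hat h)$ is the map of $I^\bot/I$ obtained by applying $h$
and transporting back from $hI$ to $I$. It tends to $1$ as $l\to\infty$,
because $h$ tends to the trivial turn at $fI$.

Again by (\ref{prod}), as $n\to\infty$ the images in $S$ of
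$\widetilde{Z^{\pm1}}$ lie in $\Sigma_\eta$ with $\eta\to0$, and their
$z$-parts stay bounded on $B$. Fix a large $l$ and then a large $n$. Define
\[
A_0=Z,\qquad A_{i+1}=A_ihA_i^{-1}.
\]
Each $\tilde A_i$ is an alternating product of the elements
$\widetilde{Z^{\pm1}}$ and $\widehat{h^{\pm1}}$. By (\ref{prod}), it lies in
$\cO$, the elements $\ell(n^\pm(\tilde A_i))$ are uniformly close to $1$,
and infinitely many of the $A_i$ are distinct.

Moreover, $n^\pm(\tilde A_i)$ are bounded. Indeed, consider the four
products $\widetilde{Z^{\pm1}}\widehat{h^{\pm1}}$ acting on the open cell
$G^-$ of $G/G^0G^+$. They preserve a small neighbourhood of $1$ in
$\ell(G^-)$. Over it they act triangularly on the central series of
$U\cap G^-$, by affine contractions on each quotient. So they preserve a
product of balls with suitably increasing radii. The argument for $n^+$ is
symmetric.

Put $M_i=m(\tilde A_i)w$. By (\ref{prod}),
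\[
M_{i+1}=M_iC_iM_i^{-1},
\]
where the $C_i$ are bounded and their linear parts are as close to $1$ as we
wish. Write $M_i=u_il_i$ with $u_i\in\cN$ and $l_i\in{\rm O}(B)$. By
induction, $l_i$ is close to $1$ for $i\ge1$, so we may assume that
$\|1-\Ad l_i\|\le\frac12$ on the Lie algebra of $\cN$. Also
$u_{i+1}=u_iv_i\,l_{i+1}u_i^{-1}l_{i+1}^{-1}$ with $v_i$ bounded. In each
quotient of the central series of $\cN$, this expresses $\log u_{i+1}$ as
$(1-\Ad l_{i+1})\log u_i$ plus a polynomial, with bounded coefficients, in
the preceding components. Hence the $u_i$ are bounded. Thus infinitely many
$A_i$ send a bounded point to a bounded point.
\end{proof}

In the next four lemmas, $\Ga$ is a Zariski dense subgroup of an exceptional
group $S$. Put
\[
\Omega=\{p\in S:\ p\xi^+,p\xi^-\in\Lambda\},\qquad
\cH=\{h\in S:\ \Omega h=\Omega\}.
\]
The group $\cH$ contains $MA$ and $w$. We write $g_n\sim g_n'$ if
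$g_n=(1+o(1))\,g_n'\,(1+o(1))$.

Let $Q\supset P$ be a proper parabolic subgroup with Levi factor
$L\supset MA$, and let $\Lambda_Q$ be the image of $\Lambda$ in $S/Q$. A
transverse pair in $S/Q$ has the form $(pQ,pwQ)$, where the frame $p$ is
determined modulo $L$. If one member of the pair is changed, there is a
unique new frame that differs from $p$ by an element of the unipotent
radical fixing the other member. So moving a frame around a closed polygon,
with an even number of sides and transverse consecutive vertices, multiplies
it by an element of $L$. This is the \emph{holonomy} of the polygon. If $Q$
is the stabilizer of $V_j$, it induces the composition of the transports on
$V_j^\bot/V_j$.

\begin{lemma}\label{hol}
Modulo the centre of $L$, the closure of the group of holonomies of even
polygons in $\Lambda_Q$, based at a given frame in $\Omega$, contains the
identity component.
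\end{lemma}
\begin{proof}
The holonomy of a quadrilateral is $z(n^+n^-)^{\pm1}$, where $n^\pm$ lie in
the two unipotent radicals. This rational map is $L$-equivariant. Its
component in each simple factor of $L$ is nonconstant, because the two
radicals generate the simple Lie algebra of $S$. The admissible pairs
$(n^+,n^-)$ are Zariski dense in any neighbourhood of $(1,1)$. So the
holonomy group is Zariski dense modulo the centre, and the Lie algebra of
its closure is an ideal. If this ideal missed a simple factor, the
corresponding component of the holonomy would be trivial near $(1,1)$, which
is impossible.
\end{proof}

\begin{lemma}\label{fibre}
Let $0\ne x\in\fa$. Suppose that for each $p\in\Omega$ there is a sequence
$\ga_n\sim pd_np^{-1}$ in $\Ga$, where $d_n\in MA$, with the following
property: each root is bounded on $\log d_n$, or tends to $\pm\infty$,
according to its sign at $x$. Then $\cH$ contains the centralizer of $x$ and
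an element $\tau$ of the Weyl group with $x\in\tau\fa^+$.
\end{lemma}
\begin{proof}
Define $\tau,\tau'$ by $x+\delta b\in\tau\fa^+$ and
$x-\delta b\in\tau'\fa^+$, where $b\in\fa^+$ is regular and $\delta>0$ is
small. Let $p$ be a frame of a loxodromic element $g\in\Ga$. Consider the
elements $\ga_ng^{\pm l_n}$, with $l_n\to\infty$ slowly. Their attracting
and repelling flags show that $p\tau,p\tau'\in\Omega$. Such frames are dense
in $\Omega$, and $\tau,\tau'$ have finite order modulo $MA$. Hence
$\tau,\tau'\in\cH$.

Let $L$ be the centralizer of $\tau^{-1}x$ and $Q=LP$. Then
$\omega=\tau^{-1}\tau'\in\cH$ is the longest Weyl element of $L$. For a
transverse pair in $S/Q$ with frame $p$, identify the fibres of
$S/P\to S/Q$ over its members by $pl\xi^-\mapsto pl\omega\xi^+$, $l\in L$.
Since $\Omega\omega=\Omega$ and transverse pairs are dense in
$\Lambda\times\Lambda$, these identifications preserve $\Lambda$ over
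$\Lambda_Q$. So the fibres of $\Lambda$ are invariant under holonomy. By
Lemma~\ref{hol} they are full fibres. Therefore $L\subset\cH$, and
$\tau L\tau^{-1}\subset\cH$.
\end{proof}

Call a regular vector $a\in\fa^+$ \emph{generic} if $\beta(a)\ne\beta(\si a)$
for all roots $\beta$ and Weyl elements $\si$ with $\beta\ne\beta\circ\si$.

\begin{lemma}\label{turn}
Let $\Ga\subset\SO(V)$ be discrete, with
$\sum_\Ga e^{-2\chi(\mu(\ga))}=\infty$. Let $e=e_0$ or $e=e_k$. Then there
are a generic $a$ and an element $\si$, representing a nontrivial involution
in the Weyl group, such that for each $p\in\Omega$ the group $\Ga$ contains
a sequence
\begin{equation}\label{X}
X_n(p)\sim p\,y_n^{-1}\si y_n\,p^{-1},\qquad y_n\in MA,\quad
\log y_n=s_n(a+o(1)),\quad s_n\to\infty .
\end{equation}
If $e=e_0$, then $\si e_0=e_0$. If $e=e_k$ and $\K=\R$, then either
$\si e_k$ is a positive multiple of $e_k$, or it is a multiple of some $e_i$
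with $0<i<k$.
\end{lemma}
\begin{proof}
The orbit $N^-e$ carries an $N^-$-invariant volume. An element $z\in MA$
acts on it through conjugation of $N^-$, with Jacobian
$\exp(-\chi_e(\log z))$. Here $\chi_e=\chi$ for $e=e_0$, and
$\chi_e=\chi+\kappa(k-1)\mu_k$ for $e=e_k$. Since
$2\chi-\chi_e\ge\kappa\mu_1$ on $\fa^+$, the form $\chi_e$ is not small. We
assume that $g_0\in\Ga\cap\Sigma\cap MA$.

\emph{Step 1: a tree of words.} The action of $\Ga$ on $\Omega/MA$ is
topologically transitive. Indeed, a high power of a loxodromic element with
repelling flag in $U_2$ and attracting flag in $U_1'$ takes some pair in
$U_1\times U_2$ into $U_1'\times U_2'$. So there is $p_*\in\Omega$, close to
$1$, with dense orbit.

Choose $\alpha_l,\beta_l\in\Ga\cap\Sigma$ such that
$\beta_lg\xi^+\to p_*\xi^+$ and $(g\alpha_l)^{-1}\xi^-\to p_*\xi^-$,
uniformly for $g\in\Sigma$. For example, take $\beta_l=\ga g_0^n$ with
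$\ga\xi^+$ close to $p_*\xi^+$ and $n$ large. Repeating terms, we may assume
that $|\mu(\alpha_l\beta_l)|\le C+l$. Put $\pi_n=\alpha_l\beta_l$, where
$2^l$ is the largest power of $2$ dividing $n$. The vectors $\mu(\pi_n)$
have a finite mean.

The Jordan projections generate a cone with nonempty interior. Hence there
is a finite set $F_0\subset\Ga\cap\Sigma$ such that the convex hull of
$\mu(F_0)$ contains a ball as large as we wish; let $b_0$ be its centre.
Take $\cF$ and $b$ from Lemma~\ref{heavy} for the form $\chi_e$, with $C$
very large. Consider the words
\[
t_1\cdots t_n,\qquad t_i=f_if_i'\pi_i,\quad f_i\in\cF,\ f_i'\in F_0 .
\]
Here $f_i$ is arbitrary, and $f_i'$ is chosen, in terms of the preceding
letters, to reduce the deviation of $\mu(t_1\cdots t_{i-1})$ from $m_{i-1}$,
where $m_n=n(b+b_0)+\sum_{i\le n}\mu(\pi_i)$. By Lemma~\ref{semi}, this
deviation stays bounded. Moving $b_0$ slightly, we make $a=\lim m_n/n$
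generic. We get a tree with $|\cF|^n$ vertices of depth $n$. Since $\cF$ is
separated, distinct rays $t$ have distinct limits
$n^-(t)=\lim n^-(t_1\cdots t_n)$.

\emph{Step 2: infinitely many rays with a common vector.} Fix a compact
neighbourhood $B$ of $1$ in $N^-$. To a vertex $g$ assign the cell
$n^-(g)z(g)Bz(g)^{-1}e$. The cells lie in a bounded part of $N^-e$, and
those of depth $n$ have volume at least $c\exp(-\chi_e(m_n))$. So for large
$n$ some point $v_n$ lies in $2^n$ cells of depth $n$. The subtree spanned
by these vertices contains a path with at least $n\log2/\log|\cF|$ branch
points.

At each time $i$ on this path, record whether it is a branch point, and
record $i$ as a $2$-adic integer. A limit of the empirical measures of these
records is shift invariant, has Haar measure as its second marginal, and
gives positive mass to branching. By Poincar\'e recurrence and Birkhoff's
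theorem, its support contains a record with the following properties: it has
infinitely many branch points; its $2$-adic integers are nonzero, so they
define a sequence of words $\pi$; and the averages of $\mu(\pi)$ tend to the
mean.

Choose vertices $g_n$ on our paths, far from the ends, from which the
records converge to this one. Pass to a subsequence along which the subtrees
below $g_n$ converge. The limit tree has infinitely many rays. Along all of
them the words $\pi$ are the same, and every $\alpha_l\beta_l$ occurs.
Vertices of equal depth have Cartan projections at bounded distance from
each other.

We may assume that the vectors $g_n^{-1}v_n$, rescaled if $e=e_k$, converge
to a vector $v$. If $g_ng$ is a vertex whose cell contains $v_n$, then by
(\ref{prod}) the rescaled vector is
\[
n^+(g_n)^{-1}\,n^-\bigl(n^+(g_n)n^-(g)\bigr)\,(e+o(1))
\]
as the depth of $g$ grows. The product of the first two factors lies in
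$n^-(g)P$ and is bounded. Therefore
\begin{equation}\label{common}
v\in n^-(t)Pe\qquad\mbox{for every ray $t$ of the limit tree.}
\end{equation}

\emph{Step 3: a pair of rays.} Let $\mathcal Z$ be an irreducible component
of positive dimension of the Zariski closure of the flags $n^-(t)\xi^+$. The
relative position of two flags is constant on a dense open subset of
$\mathcal Z\times\mathcal Z$. By symmetry it is an involution, and it is
nontrivial. Choose three rays whose flags are pairwise in this position.

Cut the three rays between $\alpha_l$ and $\beta_l$, at the same depth, and
let $l$ and the depth tend to infinity. The initial segment $g_l$ of a ray
$t$ has the form
\[
g_l=n^-(t)\,z_l\,p_l^{-1},\qquad z_l\in MA,\quad p_l\to p_* .
\]
Here $p_l$ is a frame of the pair formed by the flag of the rest of the ray
and $g_l^{-1}\xi^-$. We have $\log z_l=\mu(g_l)+O(1)$, so we may assume that
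the ratios of the $z_l$ for different rays converge. If $e=e_k$, then by
(\ref{common}) the vector $g_l^{-1}v$ is a scalar multiple of
$p_*(e_k+o(1))$. In the real case, select two of the rays and a subsequence
for which these scalars have the same sign. Otherwise select any two rays.
Call them $t,t'$.

Write $n^-(t)\in qP$ and $n^-(t')\in q\si_0P$, where $\si_0$ represents the
involution. Conjugation by $z_l^{-1}$ contracts $N$. Hence
$g_l^{-1}g_l'\sim p_*y_l^{-1}\si y_lp_*^{-1}$, where $\si\in\si_0MA$ and
$y_l$ is a fixed multiple of $z_l$. This is (\ref{X}) for $p_*$. The set of
$p$ for which (\ref{X}) holds is closed, and is invariant under $\Ga$ on the
left and $MA$ on the right. So it contains $\Omega$.

By (\ref{common}), $q^{-1}v\in Pe\cap\si_0Pe$. Since $Pe_0=e_0+V_k$, the
case $e=e_0$ gives $\si e_0=e_0$. Since $Pe_k=V_k\setminus V_{k-1}$, the
case $e=e_k$ gives $\si e_k\in V_k$. If $\si$ preserves the line of $e_k$,
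its eigenvalue there is the limit of the ratio of the two scalars above, so
it is positive.
\end{proof}

\begin{lemma}\label{trivial}
Under the assumptions of Lemma~\ref{turn}, $\Ga$ has a trivial turn.
\end{lemma}
\begin{proof}
First let $\si$ be given by Lemma~\ref{turn} for either choice of $e$. Put
$x=\si a-a$. Let $B$ be the kernel of $x$ in $V$. It is spanned by $e_0$ and
those $e_{\pm i}$ whose lines are fixed by $\si$, so $c=\si|_B$ is diagonal.
Let $I$ be the sum of the positive eigenspaces of $x$, and $j=\dim I$. Since
$\si x=-x$, the sequence $X_n(p)$ converges to the turn $(pI,pcp^{-1},pI)$.

By (\ref{prod}), applied to the grading defined by $x$, we have
$X_n(p)X_n(pw)\sim pd_np^{-1}$, where $d_n\in MA$ satisfies the hypothesis
of Lemma~\ref{fibre}. On $B$ we have $d_n=c\,wcw^{-1}=1$. So $\cH$ contains
the centralizer of $x$ and an element $\tau$ with $\tau V_j=I$. Replacing
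$p$ by $p\tau^{-1}$, we see that
\[
(J,\ {\rm transport},\ J')
\]
is a limit of $\Ga$ for $(J,J')=(pV_j,pV_{-j})$, $p\in\Omega$. By density,
the same is true for every transverse pair in the image $\Lambda_j$ of
$\Lambda$ in the space of isotropic $j$-planes. Composing these limits with
our turn, we can multiply $c$ by the holonomy of any even polygon in
$\Lambda_j$. By Lemma~\ref{hol},
\begin{equation}\label{coset}
\mbox{every element of $c\,\SO(B)^\circ$ is realized by a turn at $pI$.}
\end{equation}

Now take $e=e_0$. Since $\det\si=1$ and $\si e_0=e_0$, the number of indices
$i$ with $\si e_i\in\K e_{-i}$ is even. As $k$ is odd and $\si$ is an
involution, the number of fixed indices is odd. Thus $\dim B\ge3$ and
$c\in\SO(B)$. If $c\in\SO(B)^\circ$, in particular if $\K=\C$, then
(\ref{coset}) gives a trivial turn.

Let $\K=\R$ and $\dim B>3$. Write $B=B'\oplus B''$, where $B'$ has signature
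$(2,2)$, and let $J\subset B'$ be an isotropic plane. The component of $c$
contains an element $r\in\SO(B')$ with $rJ$ transverse to $J$. Conjugate $r$
by a one-parameter subgroup of $\SO(B')$ that expands $J$. In the limit we
get a trivial turn of rank $j+2$.

There remains the case where $B$ has signature $(2,1)$, $j=k-1$ and
$c\notin\SO(B)^\circ$. Apply Lemma~\ref{turn} with $e=e_k$, and denote the
new objects by $\si',x',c'$. If $k$ is the only fixed index of $\si'$, then
$c'$ is diagonal with positive entries, and (\ref{coset}) for $\si'$
finishes the proof.

Otherwise $\si'$ either fixes $k$ and some index $i<k$, or interchanges
them. In both cases the root $\mu_i+\mu_k$ vanishes on $x'$, so $\cH$
contains the corresponding subgroup ${\rm SL}_2(\R)$. Join $1$ to $-1$ in
this subgroup by a path $h_s$. The pairs $(ph_sV_{k-1},ph_sV_{1-k})$,
$p\in\Omega$, form a closed path of transverse pairs in $\Lambda_{k-1}$. A
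fine subdivision of this path gives an even polygon. By continuity, its
holonomy lies in the same component as the restriction of $h_1$ to
$\langle e_k,e_0,e_{-k}\rangle$, namely ${\rm diag}(-1,1,-1)$. This is the
non-identity component of $\SO(2,1)$. Multiplying $c$ by this holonomy, we
reach $\SO(B)^\circ$, and hence a trivial turn.
\end{proof}

We turn to part 3) of Theorem~\ref{parts}. In the next three lemmas its
hypotheses hold and, for a contradiction, \emph{$Y/\Ga$ is assumed to be
compact}.

Let $G'=S\ltimes U'$ be the normal closure of $S$ in $G$, and
$\Ga'=\Ga\cap G'$. Since $G/G'$ is unipotent, $\Ga'$ contains a term of the
lower central series of $\Ga$. So $\Ga/\Ga'$ is nilpotent and $\Ga'$ is
Zariski dense in $G'$.

Choose the central series in (\ref{tower}) to pass through $U'$ and
$[U',U']$. The module $U'/[U',U']$ has no trivial summand, and $V$ is the
only nontrivial layer. Therefore the quotient of $Y$ by $[U',U']$ is
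\[
Y_1=\bar Y\times V,\qquad \bar Y=Y/G',\qquad
\ga(x,y)=(\ga x,\ \ell(\ga)y+\Phi(\ga;x)).
\]
The group $G'$ acts on each fibre $\{x\}\times V$ as $S\ltimes V$. Its orbit
in $Y$ over $x$ has first layer $V$, and the other layers are trivial. Fix
compact sets $\bar D\subset\bar Y$ and $D\subset V$ with
$\Ga(\bar D\times D)=Y_1$.

\begin{lemma}\label{proper}
$\Ga$ acts properly on $Y_1$.
\end{lemma}
\begin{proof}
Suppose not. For compact $\mathcal C\subset Y_1$ put
$\Ga_{\mathcal C}=\{\ga:\ga\mathcal C\cap\mathcal C\ne\emptyset\}$. Let $j$
be the largest index such that $\mu_j$ is unbounded on some
$\Ga_{\mathcal C}$. By discreteness, $j\ge1$. Take a sequence
$\ga_n\in\Ga_{\mathcal C}$ of rank $j$. We may assume that $\ga_n$ maps the
fibre over $x_n'$ to the fibre over $x_n$, that $x_n'\to x'$ and $x_n\to x$,
and that these affine maps converge to a limit $(E,c,E')$. The leaves $E,E'$
lie over $x,x'$ and are parallel to $I^\bot,I'^\bot$.

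\emph{The case $j<k$.} For $y\in E$ choose $h\in\Ga$ with
$h^{-1}(x,y)\in\bar D\times D$. The norm $|\ell(h)^{-1}\cdot|$ induces a
norm $N_E(y)$ on $B=I^\bot/I$. Define norms along any other leaf in the same
way.

Suppose that $c[y']=[y]$, and let $h,h'$ be chosen for $y,y'$. For large
$n$, the element $h^{-1}\ga_nh'$ lies in $\Ga_{\mathcal C_0}$, where
$\mathcal C_0$ is a fixed compact neighbourhood of $\bar D\times D$. The
function $\mu_{j+1}$ is bounded on $\Ga_{\mathcal C_0}$. Hence
\begin{equation}\label{norms}
\mbox{$c$ carries $N_{E'}(y')$ to $N_E(y)$ up to a factor $C_0$,}
\end{equation}
where $C_0$ does not depend on the sequence or on any of the choices. In
particular, $N_E$ is well defined on $E/I$ up to a bounded factor. It is
bounded on compact sets. For an affine isometry $g$ of $E/I$ let
$|g|\in[0,\infty]$ be the supremum over $y$ of the logarithm of the
bi-Lipschitz constant of $\ell(g)$ from $N_E(y)$ to $N_E(gy)$. Then
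$|gg'|\le|g|+|g'|$.

Let $f,f'\in\Ga'$ be such that $fE$ and $f'E$ are transverse. Apply
(\ref{norms}) to the sequences $f\ga_n$, $f'\ga_n$ and
$(f\ga_n)^{-1}f'\ga_n$. We find that the transport from $f'E$ to $fE$
preserves the norms up to a uniform factor. Let $\theta(f)$ be the map of
$E/I$ obtained by applying $f$ and transporting back from $fE$ to $E$. Then
\begin{equation}\label{theta}
|\theta(f)|\le C\qquad\mbox{for all $f\in\Ga'$ with $fE$ transverse to $E$.}
\end{equation}
Let $\Delta$ be the group generated by the maps $\theta(f)$ and by the
compositions of transports around closed polygons in $\Ga'E$. The function
$|\cdot|$ is finite on $\Delta$. The Zariski closure of the linear part of
$\Delta$ contains $\SO(B)$.

The group $\Delta$ is not discrete. Indeed, let $g\in\Ga'$ be loxodromic.
For generic $f$, the leaves $g^nfE$ converge to a leaf $E_g$. The leaves of
$\Ga'E$ in any neighbourhood of $E_g$ are Zariski dense, because the Zariski
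closure of $\{g^n:n\ge n_0\}$ contains $1$. Consider quadrilaterals with one
vertex $E$ and the other three near generic translates of $E_g$. Their
affine holonomies are bounded. They take infinitely many values, since the
linear holonomy is a nonconstant rational function, as in Lemma~\ref{hol}.

So the Lie algebra of the closure $\bar\Delta$ is nonzero, and it is
normalized by $\Delta$. If it contains a nonzero translation, it contains
all translations. Otherwise it is isomorphic to $\mathfrak{so}(B)$ and has a
unique fixed point, which is then fixed by $\Delta$.

Put $\theta_n=\theta(fg^nf')$ with generic $f,f'\in\Ga'$. Up to bounded
factors on both sides, $\theta_n$ is the action of $g^n$ on the quotient of
$E_g$. Since $j<k$, its linear part grows exponentially. On the other hand,
it sends a bounded sequence of points to points $y_n$ with $|y_n|=O(n)$. If
$\Delta$ has a fixed point, the exponential growth contradicts
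(\ref{theta}).

So $\bar\Delta$ contains all translations. The space $B$ is spanned by
expanding directions of elements of $\Delta$. Hence there is a compact set
$\mathcal Q\subset\bar\Delta$ such that the translation by $y_n$ lies in
$\mathcal Q^l$ with $l=O(\log n)$. Let $\mathcal U$ be a compact
neighbourhood of $1$ in $\bar\Delta$. Choose a finite set $F\subset\Delta$
with $\mathcal{UQ}\subset F\mathcal U$. Then
$\mathcal Q^l\subset F^l\mathcal U$, so there is $\delta_n\in F^l$ with
$\delta_n^{-1}y_n$ bounded. The map $\delta_n^{-1}\theta_n$ sends a bounded
point to a bounded point, and $|\delta_n^{-1}\theta_n|=O(\log n)$ by
(\ref{theta}). So its linear part grows at most polynomially. The same holds
for $\delta_n$, and hence for $\theta_n$. This is a contradiction.

\emph{The case $j=k$.} Now $E/I$ is a line over $\K$. Each map $\theta(f)$
with $f$ generic is a point reflection, because $we_0=-e_0$. Write
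$\ell(\ga_n)=q_na_nq_n'$ with $q_n\to q$ and $q_n'\to q'$. Choose $b$ from
the asymptotic signs of the weights on $\mu(\ga_n)$, as in
Lemma~\ref{zass}. Then $\mu_k(b)>0$. By Zariski density and compactness,
there is a finite set $F\subset\Ga'$ such that each flag $\xi$ is uniformly
transverse to $f\xi$ for some $f\in F$.

Let $y'\in E'$ be arbitrary. Choose $h\in\Ga$ with
$h^{-1}(x',y')\in\bar D\times D$, and then $f\in F$ for the flag
$h^{-1}q'^{-1}\xi^-$. On the quotient of the leaf $h^{-1}E'$, the element
$f$ defines a reflection whose centre is at uniformly bounded distance from
$[h^{-1}y']$. So the elements
\[
X_n=\ga_nhfh^{-1}\ga_n^{-1}\in\Ga',
\]
acting over $x_n$, converge to a turn at $E$ which is a reflection with
centre $c[y']+O(1)$.

Fix $f'\in\Ga'$ with $f'q\xi^+$ transverse to $q\xi^+$. By (\ref{prod}),
$X_nf'$ is hyperbolic for large $n$. Its attracting leaf over $x_n$ tends to
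$E$. Its Margulis invariant therefore tends to the translation given by the
product of the two reflections. In a fixed coordinate on $E/I$ this is
$2c[y']+O(1)$, uniformly in $y'$.

Choose finitely many points $y'$ for which these limits positively span
$\K$, and then fix a large $n$. By Lemma~\ref{even}\,b), $\Ga'$ does not act
properly on the $G'$-orbit over $x_n$ in $Y$. This is a contradiction.
\end{proof}

We may assume that $\Ga'$ contains $g_0$ with
$\ell(g_0)\in\Sigma\cap MA$, and that $\mu_k$ is as large on $\Sigma$ as we
need. For $x\in\bar D$ put
\[
\Ga_x=\{\ga\in\Ga:\ \ell(\ga)\in\Sigma,\ \ga^{-1}x\in\bar D\}.
\]
We regard $\ga\in\Ga_x$ as the affine map of $V$ from the fibre over
$\ga^{-1}x$ to the fibre over $x$. By Lemma~\ref{proper}, for each ball
$\mathcal B\subset V$,
\begin{equation}\label{mult}
\mbox{the sets $\ga\mathcal B$, $\ga\in\Ga_x$, have multiplicity bounded
independently of $x$.}
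\end{equation}

\begin{lemma}\label{small}
The form $\chi$ is small.
\end{lemma}
\begin{proof}
Otherwise take $\cF\subset\Ga'$ and $b$ from Lemma~\ref{heavy}, and fix
$x\in\bar D$. For $\ga=t_1\cdots t_n$ with $t_i\in\cF$, let $p_i$ be a
bounded frame of the pair
$(t_{i+1}\cdots t_n\xi^+,(t_1\cdots t_i)^{-1}\xi^-)$. In these frames $t_i$
has the form $y\mapsto z_iy+O_\cF(1)$, where $z_i\in MA$ expands $V_k$,
contracts $V_{-k}$ and fixes $e_0$.

Solve $y_{i-1}=t_iy_i$, prescribing that the $V_k$-component of $y_0$ and
the other components of $y_n$ vanish. Then $|y_n|=O_\cF(1)$,
$|y_0|=O_\cF(n)$ and $\ga y_n=y_0$. So the image under $\ga$ of a fixed ball
meets a ball of radius $O_\cF(n)$ in a set of volume at least
$ce^{-\chi(\mu(\ga))}$. By (\ref{mult}) and Lemma~\ref{semi}, the quantity
$|\cF|^ne^{-n(\chi(b)+C_0)}$ grows at most polynomially, where $C_0$ does
not depend on $\cF$. This is false if $|\cF|>e^{\chi(b)+C_0}$.
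\end{proof}

For $t\in\Ga_x$ let $\omega_i(t)$ be the distance from $0$ to the leaf
$tV_i^\bot$. Clearly $\omega_i\le\omega_k$. Let $\ga\in\Ga_x$ and
$t\in\Ga_{\ga^{-1}x}$. By (\ref{prod}),
\begin{equation}\label{frame}
\ell(\ga)=p\,z\,q,\qquad p=n^-(\ell(\ga t)),\quad z\in MA,\quad
\log z=\mu(\ga)+O(1),
\end{equation}
where $q$ is bounded and $q\,\ell(t)V_i^\bot=V_i^\bot$ for all $i$. The norm
of $z$ on $V/V_i^\bot$ is at most $Ce^{-\mu_i(\ga)}$. Hence, if
$\ga y'=y$, then
\begin{equation}\label{offset}
\omega_i(\ga t)\le|y|+e^{-\mu_i(\ga)/2}\bigl(|y'|+\omega_i(t)\bigr),
\qquad e^{-\mu_i(\ga)/2}\le\tfrac12 .
\end{equation}

For $R>1$ put $v(\ga)=\prod_{i=1}^k\min(1,e^{\mu_i(\ga)}/R)^\kappa$. A
translate $\ga D$ meets the ball of radius $R$ in a set of volume at most
$Ce^{-\chi(\mu(\ga))}v(\ga)R^{\kappa k}$. The translates with
$\ga^{-1}x\in\bar D$ cover the fibre over $x$. Apply Lemma~\ref{semi}\,3) to
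$\Ga'$. We get sets $\mathcal A_x\subset\Ga_x$ such that
\begin{equation}\label{cover}
\sum_{\ga\in\mathcal A_x}e^{-\chi(\mu(\ga))}v(\ga)\ge cR^{\kappa(k+1)},
\end{equation}
and each $\ga\in\mathcal A_x$ sends some $y'$ with $|y'|\le C_1$ to some $y$
with $|y|\le C_1R$. The constants do not depend on $x$ or $R$. By
Lemma~\ref{proper}, the union of the sets $\mathcal A_x$ is finite for each
$R$.

\begin{lemma}\label{count}
Fix $1\le j\le k$, $\rho>0$ and $g\in\Ga_x$. Consider those
$\ga\in\mathcal A_x$ for which $\mu_{j+1}(\ga),\dots,\mu_k(\ga)$ have
prescribed integer parts and $t=\ga^{-1}g$ satisfies
\[
\ell(t)\in\Sigma,\qquad \omega_j(t)\le\rho,\qquad \omega_k(t)\le5C_1R .
\]
The sum of $v(\ga)$ over these $\ga$ is at most $C(\rho)R^{\kappa(k+1-j)}$.
\end{lemma}
\begin{proof}
The element $p$ in (\ref{frame}) is the same for all these $\ga$. Use the
coordinates $u_0,u_{\pm i}$ given by the basis $pe_0,pe_{\pm i}$. The leaf
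$gV_i^\bot$ is obtained by fixing $u_{-1},\dots,u_{-i}$.

Move the point $y'$ along $q^{-1}V_{-j}$ to the leaf $tV_j^\bot$. The new
point has norm at most $C(\rho)$, and its image under $\ga$ has norm at most
$C(\rho)R$. In $gV_j^\bot$ take the box centred at this image whose sides
are $\min(e^{\mu_i(\ga)},R)$ in $u_i$, $1$ in $u_0$, and $e^{-\mu_i(\ga)}$
in $u_{-i}$, $i>j$. It lies in $\ga\mathcal B$ for a ball $\mathcal B$
depending only on $\rho$. Its volume is comparable to
\[
v(\ga)R^{\kappa k}\prod_{i>j}e^{-\kappa\mu_i(\ga)} .
\]
Since $\omega_k(t)\le5C_1R$, the coordinate $u_{-i}$, $i>j$, differs on this
box by at most $C(\rho)Re^{-\mu_i(\ga)}$ from its value on $gV_k^\bot$. So
all the boxes lie in one region of volume at most
\[
C(\rho)R^{\kappa(k+1)}\prod_{i>j}\bigl(Re^{-\mu_i(\ga)}\bigr)^\kappa .
\]
It remains to apply (\ref{mult}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{parts}]
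Part 1) is Lemma~\ref{even}\,a). Part 2) follows from 1) and
Lemmas~\ref{zass} and~\ref{trivial}.

For 3), we keep the notation above. Let $j$ be the largest index such that
$\chi-\delta\mu_j$ is not small for any $\delta>0$; put $j=0$ if there is
none. Then
\[
\lambda=\chi-\delta_0\mu_{j+1}
\]
is small for some $\delta_0>0$. For $j=k$ this is Lemma~\ref{small}. Put
$\psi(\ga)=e^{-\lambda(\mu(\ga))}$, and let $\psi(\mathcal T)$ be the sum of
$\psi$ over a set $\mathcal T$. By Lemma~\ref{semi}, $\psi$ is
multiplicative over $\Sigma$ up to bounded factors.

For a fixed large $R$ we construct sets $\mathcal T_n(x)\subset\Ga_x$,
$x\in\bar D$, such that
\[
\omega_k\le4C_1R\ \mbox{ and }\ |\mu|\le C(R)(n+1)\ \mbox{ on }
\mathcal T_n(x),\qquad \psi(\mathcal T_n(x))\ge2^n\psi(g_0).
\]
This contradicts the smallness of $\lambda$. Put $\mathcal T_0(x)=\{g_0\}$.

We use two ways of reducing the distances $\omega_i$ on a set
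$\mathcal T=\mathcal T_n(x')$. In both, $\omega_k$ stays below $5C_1R$ by
(\ref{offset}).

(i) Multiply on the left by $g_0^l$, where $l=\lceil\log_2(4C_1R)\rceil$. By
(\ref{offset}), $\omega_k$ becomes bounded independently of $R$. The sum
$\psi(\mathcal T)$ is multiplied by at least $R^{-C_2}$, where $C_2$ does
not depend on $R$.

(ii) If $j\ge1$, take $\cF\subset\Ga'$ and $b$ from Lemma~\ref{heavy} for
the form $\chi-\mu_j/8$, with $C$ large. Multiply on the left by all
products of $\lceil2\log(4C_1R)/(\mu_j(b)-1)\rceil$ elements of $\cF$. By
(\ref{offset}), $\omega_j$ becomes bounded independently of $R$. Since $\cF$
is separated, each factor multiplies $\psi(\mathcal T)$ by at least
$e^{-\mu_j(b)/8}$. So the total factor is at least $cR^{-1/2}$. If $j=0$, we
leave $\mathcal T$ unchanged.

Split $\mathcal A_x$ into two parts, according to whether or not
$\delta_0\mu_{j+1}(\ga)\ge C_2\log R$. Let $\mathcal A$ be a part that
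carries at least half of the sum (\ref{cover}). Let $\mathcal T_{n+1}(x)$ be
the set of products $\ga t$, where $\ga\in\mathcal A$, and $t$ is obtained
from $\mathcal T_n(\ga^{-1}x)$ by (i) if $\mathcal A$ is the first part and
by (ii) if it is the second. By (\ref{offset}), $\omega_k\le4C_1R$ on this
set. The bound on $|\mu|$ is clear.

Suppose that, for each product $g$, the sum of $v(\ga)$ over its
representations $g=\ga t$ is at most $\mathcal M$. Then
\begin{equation}\label{step}
\psi(\mathcal T_{n+1}(x))\ge\frac c{\mathcal M}
\sum_{\ga,t}v(\ga)\psi(\ga)\psi(t).
\end{equation}
For the first part, Lemma~\ref{count}, with $k$ in place of $j$, gives
$\mathcal M=CR^\kappa$. Also $\psi(\ga)\ge R^{C_2}e^{-\chi(\mu(\ga))}$, which
compensates for the loss in (i). So (\ref{cover}) and (\ref{step}) gain a
factor $cR^{\kappa k}$.

For the second part, the integer parts of $\mu_{j+1},\dots,\mu_k$ take
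$O(\log^kR)$ values. Hence $\mathcal M=CR^{\kappa(k+1-j)}\log^kR$ if
$j\ge1$, by Lemma~\ref{count}. If $j=0$, then $\mathcal M=C\log^kR$, by
Lemma~\ref{semi}\,2) and discreteness. So (\ref{cover}) and (\ref{step})
gain a factor of at least $cR^{1/2}/\log^kR$.

For large $R$ both factors exceed $2$. This completes the construction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $\Ga$ is Zariski dense and acts properly and cocompactly. The
Zariski closure $U_0$ of the discrete group $\Ga\cap U$ is normal in $G$,
and $\Ga\cap U$ is cocompact in it. So $\Ga/(\Ga\cap U)$ acts properly and
cocompactly on $G/U_0H$, and we may assume that $\Ga\cap U=1$.

By Auslander's theorem \cite[Theorem 8.24]{Ra}, the identity component of
the closure of $\ell(\Ga)$ is solvable. It is normalized by a Zariski dense
subgroup of $S$, so it is trivial, and $\ell(\Ga)$ is discrete. The group
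$\Ga$ is finitely generated, so by Selberg's lemma we may assume that it is
torsion free. Comparing cohomological dimensions, as in \cite{FG}, we get
\begin{equation}\label{dim}
\dim Y\le\dim S/K .
\end{equation}

By Theorem~\ref{parts}\,1), some layer is not even. It is nontrivial and has
a zero weight. The irreducible modules of a complex simple Lie algebra whose
dimension is less than that of the algebra are listed in \cite{AVE}. The
nontrivial ones with a zero weight are the standard modules of $B_k$, $G_2$
and $F_4$, and the module $\Lambda^2_0$ of $C_k$. The longest Weyl element
acts on their zero weight spaces as $(-1)^k$, $-1$, $1$ and $1$,
respectively.

By (\ref{dim}), our layer comes from this list. (For complex $S$, a tensor
product of nontrivial holomorphic and antiholomorphic modules is too large.)
For a non-split real form of $B_k$, the Weyl group of $M^\circ$ reverses the
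zero weight vector, so the standard module is even. Hence, after we factor
out the kernel of the action, $S$ is exceptional and $V$ is a layer.

The only other nontrivial module on the list in \cite{AVE} for these groups
is the spin module. By (\ref{dim}) it cannot occur together with $V$, since
$2^k+2k+1>k(k+1)$. So each layer is $V$ or trivial. By
Theorem~\ref{parts}\,3), $V$ occurs at least twice. Then (\ref{dim})
excludes $G_2$, and $S=\SO(V)$.

Let $D\subset Y$ be compact with $\Ga D=Y$, and let $n=\dim Y$. By
(\ref{tower}) and Fubini's theorem, $\ga D$ meets the coordinate ball of
radius $R$ in a set of volume at most $Ce^{-2\chi(\mu(\ga))}R^{n-1}$. These
sets cover the ball, so
\[
\sum_{\ga\in\Ga}e^{-2\chi(\mu(\ga))}\ge cR\qquad\mbox{for all }R>1 .
\]
This contradicts Theorem~\ref{parts}\,2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{affine}]
Passing to a subgroup of finite index, we may assume that the Zariski
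closure $G$ of $\Ga$ in the affine group is connected. If the assertion
fails, then $G=S\ltimes U$, where $S$ is simple and its Weyl group contains
$-1$. By Auslander's theorem, as above, the image of $\Ga$ in $S$ is
discrete. Since it is Zariski dense, $S$ is not compact.

The group $S$ fixes a point $o\in\R^n$. The orbit $Y=Go=Uo$ is closed,
because $U$ is unipotent. So $\Ga$ acts properly and cocompactly on $Y$,
contrary to Theorem~\ref{main}.
\end{proof}

\end{document}
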